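# Driven two-species annihilation as tree pruning: the $t^{-1/3}$ decay law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the reaction $A+B\to\emptyset$ on $\mathbb Z$ for hard-core particles, with both species biased in the same direction. In 1995, Janowsky and Ispolatov, Krapivsky and Redner predicted that the density decays as $t^{-1/3}$, in place of the $t^{-1/4}$ found without bias. We prove this prediction with exact asymptotics, for every bias $\gamma>0$ and every initial density $\rho_0$: the density is asymptotic to $c_*(\rho_0/\gamma t)^{1/3}$ with a universal constant $c_*$. The rescaled charge potential converges to the viscosity solution of $u_t=u_x|u_x|$ with Brownian initial data, and the species segregate on the length scale $t^{2/3}$. The proof treats annihilation as a pruning of the level set tree of the potential, following the approach of Kovchegov and Zaliapin to ballistic annihilation.

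## 1. Introduction

Two-species annihilation is a basic example of a reaction whose speed is set by the fluctuations of the initial state. When the species have equal densities, local surpluses of either one grow into single-species domains. In one dimension the density then decays as $t^{-1/4}$ [16, 19]. Bramson and Lebowitz [6] proved this for independent random walks, and Belitsky [3] for symmetric walks with exclusion.

For independent walks, a drift common to both species leaves the exponent unchanged. With exclusion it does not. Janowsky [10, 11] observed faster decay and proposed the exponent $1/3$. Ispolatov, Krapivsky and Redner [8] explained it by a Burgers-type nonlinearity inside each domain. The mechanism is still under study in the physics literature [17]. To our knowledge, the exponent has not been proved for any bias.

### 1.1. The model

Each site of $\mathbb Z$ is empty or holds one particle, of type $A$ or $B$. A particle attempts to jump right at rate $p$ and left at rate $q$, where
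$$p+q=1,\qquad \gamma:=p-q\in(0,1].$$
A jump onto a particle of the same type is suppressed. A jump onto a particle of the other type removes both. Initially the sites are independent, and each type has probability $\rho_0/2$, where $0<\rho_0\le1$. We write $\rho(t)$ for the probability that the origin is occupied at time $t$.

### 1.2. Decay law and scaling limit

The main result (Section 6, Theorem 3) is
$$\rho(t)\sim c_*\Big(\frac{\rho_0}{\gamma t}\Big)^{1/3},\qquad t\to\infty,$$
where $c_*\in(0,\infty)$ depends on neither $\gamma$ nor $\rho_0$. It is the mean total variation per unit length, at time 1, of the solution of
$$u_t=u_x|u_x| \tag{1}$$
started from a two-sided Brownian motion. This solution is the scaling limit of the model in the frame moving at speed $\gamma$ (Section 4, Theorem 1). We also identify $t^{2/3}$ as the scale of segregation (Section 6, Corollary 1).

### 1.3. Annihilation as pruning

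Kovchegov and Zaliapin [13] showed that two-speed ballistic annihilation prunes the level set tree of a potential. For a random walk potential this tree is a critical Galton–Watson tree, and its survival probabilities under pruning are explicit. Earlier forms of these ingredients are Neveu's tree erasure [15] and the surface representation of Belitsky and Ferrari [4].

Our pruning is random and acts on both peaks and valleys, so the invariance theorem of [13] does not apply. Two estimates replace it.

- The part of the tree that survives erasure to depth $k$ can only shrink. Its density is therefore at most the Galton–Watson value, which is of order $1/k$.
- A subtree of height $j$ and width $w$ is eroded in time of order $w^2/j$. The subtrees of height at most $k$ that are too wide to be eroded in time $t$ have total density $O(\sqrt{k/t})$.

The two bounds balance at $k=t^{1/3}$.

We also use the description of exclusion by queues [12], including particle-dependent rates [5, 14], and the method of relaxed limits for monotone schemes [1, 2]. For Hamilton–Jacobi limits of monotone growth models on the Euler scale, see [18]. Here the density tends to zero and the initial data are rough.

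Section 2 introduces the tree. Section 3 constructs barriers, which Section 4 uses to derive (1). Section 5 estimates the speed of pruning, Section 6 proves the decay law, and Section 7 discusses what remains open. Constants $c,C$ may depend on $\gamma$ and may change from line to line. We omit integer rounding where it plays no role.

## 2. The level set tree of the potential

### 2.1. Potential

Let $\eta_t(x)$ equal $1$, $-1$ or $0$ according to whether $x$ holds an $A$, a $B$ or nothing. Give each bond $\{x,x+1\}$ a right clock of rate $p$ and a left clock of rate $q$. The *potential* satisfies $h_0(0)=0$ and $h_t(x)-h_t(x-1)=\eta_t(x)$. When a clock of $\{x,x+1\}$ rings, only $h(x)$ changes:
$$h(x)\leftarrow\begin{cases}\operatorname{median}\{h(x-1),\,h(x+1)-1,\,h(x+1)+1\}&\text{(right clock)},\\ \operatorname{median}\{h(x+1),\,h(x-1)-1,\,h(x-1)+1\}&\text{(left clock)}.\end{cases}\tag{2}$$
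These rules are nondecreasing in $h$. They commute with adding a constant and with $h\mapsto-h$.

The law of $\eta$ is invariant under translations and under exchange of the species. We use the mass transport principle: under a translation-covariant rule, the expected mass sent by a site equals the expected mass it receives.

### 2.2. Edges, heights and widths

The *level* of a particle at $x$ is $\max\{h(x-1),h(x)\}$. Particles keep their levels and their order, and only particles of equal level annihilate. On each level the two types alternate.

An $A$ particle of level $k$ at site $a$ opens an *edge* $[a,b)$. Here $b$ is the position of the next particle of level $k$, or $\infty$ if there is none. The *width* of the edge is $b-a$, and its *height* is $\sup_{[a,b)}h-k+1$. Its children are the edges of level $k+1$ that it contains.

This defines the level set tree of $h$. An annihilation $AB$ removes a leaf of this tree, and an annihilation $BA$ removes a leaf of the tree of $-h$.

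Let $\nu_t(\mathcal P)$ be the probability that at time $t$ the origin opens an edge with property $\mathcal P$. The total mass of $\nu_t$ is $\rho(t)/2$. Distinct edges of the same finite height are disjoint, so
$$\nu_t(\text{height}=j,\ \text{width}>w)\le 1/w.\tag{3}$$

**Lemma 1 (Tall edges).** *For $t\ge0$ and integers $k\ge0$, $L\ge1$,*
$$\nu_t(\text{height}>k)\le\frac{\rho_0}{2(k+1)},\qquad \mathsf E\big(|h_t(L)-h_t(0)|-k\big)_+\le\frac{\rho_0L}{k+1}.$$

*Proof.* At $t=0$ the first bound is an equality, by the gambler's ruin formula. This is the discrete counterpart of the survival probability in [13, Theorem 3(b)].

At time $t$, an edge of level $m$ and height greater than $k$ contains an $A$ particle of level $m+k$. Take the first such particle, and map the edge to the level-$m$ edge that contained this particle at time $0$. The image has height greater than $k$.

The map is injective. Indeed, particles chosen in two different edges of level $m$ are separated by a $B$ particle of level $m$, which also separated them at time $0$. Mass transport gives the first bound.

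If $h_t(L)-h_t(0)=n>k$, then at least $n-k$ edges of height greater than $k$ open in $\{1,\dots,L\}$. The second bound follows by symmetry. ∎

### 2.3. Subsolutions and barriers

All processes below are integer-valued and piecewise constant in time.

- A process $g_t(x)$ is a *subsolution* if $g(x)$ increases only when a clock of $\{x,x+1\}$ rings, and its value after any such ring is at most that given by (2) applied to $g$.
- A process $f$ is a *barrier* in a region if, in that region, it obeys (2) at every ring and can only increase at other times.

A *box* is a set $\{(t,x):t_1\le t\le t_2,\ |x-x_0-\gamma t|\le L\}$.

**Lemma 2 (Comparison in a box).** *Let $g$ be a subsolution and $f$ a barrier in a box. If $g\le f$ at time $t_1$ and within distance $2$ of the lateral sides, then $g\le f$ throughout the box.*

*Proof.* A first violation could occur only at a ring, at a site whose neighbours lie in the box. Monotonicity of (2) excludes this. ∎

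**Lemma 3 (Subtrees are subsolutions).** *Take a finite edge of level $k$ and height $j$, and let $a_t,b_t$ be the positions of its end particles. Put*
$$g_t=(h_t-k+1)\mathbf 1_{[a_t,b_t)}$$
*while both particles are alive, and $g_t=0$ afterwards. Then $g$ is a subsolution and $0\le g\le j$.*

*Proof.* The bounds hold because no particles are created and levels are preserved.

Consider a ring at $\{x,x+1\}$. If the new value of $g(x)$ is zero, the required inequality holds because $g\ge0$. Otherwise both end particles are alive, and the ring changes $g$ at most at $x$. After the ring, $g=h-k+1$ at $x-1$, $x$ and $x+1$. So $g(x)$ was updated exactly by (2). ∎

## 3. Rigid trains

Our barriers are groups of like particles whose rates are adjusted so that they travel without changing shape.

Choose $N\ge1$, a velocity $v$, and $r_1,\dots,r_{N-1}\in(0,1)$. Put $r_0=r_N=0$ and
$$c_i=v-\gamma+pr_i-qr_{i-1}.$$
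A *train* consists of particles $X_1<\dots<X_N$ of one species. They move by the bond clocks, with exclusion, and ignore the original system. Each also has a private clock, whose jumps obey exclusion too:

- if $c_i>0$, particle $i$ attempts extra right jumps at rate $c_i/(1-r_i)$;
- if $c_i<0$, it attempts extra left jumps at rate $|c_i|/(1-r_{i-1})$.

The total right and left rates $p_i,q_i$ then satisfy
$$p_i(1-r_i)-q_i(1-r_{i-1})=v.\tag{4}$$
Left jumps of $A$ particles and right jumps of $B$ particles raise the potential. Hence the potential of an $A$ train is a barrier where $c_i\le0$, and that of a $B$ train is a barrier where $c_i\ge0$.

The gaps $G_i=X_{i+1}-X_i-1$ form an open Jackson network, and (4) gives its traffic equations. By Jackson's theorem [9], the product law with $\mathsf P(G_i=k)=r_i(1-r_i)^k$ is stationary. We start from this law, with $X_1(0)$ deterministic. The mean of $X_{i+1}-X_i$ is then $1/r_i$.

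**Lemma 4 (Rigid motion).** *Fix $K\ge1$ and $\delta>0$. Suppose that $r$ is small enough, depending on $K$ and $\gamma$, that $r/K\le r_i\le Kr$ for $1\le i<N$, and that $|v-\gamma|\le Kr$. For $T>0$, put $\Lambda=rT+N/r$. Then*
$$\mathsf P\Big(\sup_{t\le T}\max_i|X_i(t)-\mathsf EX_i(0)-vt|>\delta\Lambda\Big)\le\frac{C(K,\delta)}{N}.$$

*Proof.* Let $I_i(t)$ be the time spent with $G_i=0$ up to time $t$. Put $e_i(t)=I_i(t)-r_it$, with $e_0=e_N=0$. By (4),
$$Y_i(t):=X_i(t)-X_i(0)-vt=M_i(t)-p_ie_i(t)+q_ie_{i-1}(t),\tag{5}$$
where $M_i$ is a martingale with $\mathsf EM_i(t)^2\le Ct$.

Choose weights $w_i\ge0$ with sum $1$ and $w_ip_i=w_{i+1}q_{i+1}$. Then $\sum w_iY_i=\sum w_iM_i$. Stationarity of the gaps gives $\|Y_i(t)-Y_k(t)\|_2\le C\sqrt N/r$ for all $i,k$. Hence, for $t\le T$,
$$\|Y_i(t)\|_2\le C(\sqrt T+\sqrt N/r)\le C\Lambda/\sqrt N.$$
The same bound holds for $X_i(0)-\mathsf EX_i(0)$. For small $r$, the ratios $q_i/p_i$ are bounded by a constant less than $1$. Solving (5) recursively, starting from $e_0=0$, therefore gives $\|e_i(t)\|_2\le C\Lambda/\sqrt N$.

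Since $I_i$ is nondecreasing and $r_iT\le K\Lambda$, the values of $e_i$ at $C(K,\delta)$ equally spaced times control its supremum up to any prescribed small multiple of $\delta\Lambda$. Chebyshev's and Doob's inequalities now give the claim for each fixed $i$.

Finally, $X_i$ increases with $i$, and the mean spacings are at most $K\Lambda/N$. So it suffices to control $C(K,\delta)$ regularly spaced labels. ∎

**Lemma 5 (Floor).** *There are $c_0,C>0$ with the following property. Let $N\ge1$ be an integer with $N\le c_0L$ and $NT\le c_0L^2$. Fix a box of half-width $2L$ and duration $T$. On an event of probability at least $1-C/N$, the following holds for every integer $m$ and every subsolution $g$. If $g\le m$ at the bottom of the box and $g\le m+N$ in the box, then $g\le m$ in the concentric box of half-width $L$.*

*Proof.* Use two trains of $N$ particles with $r_i=r=8N/L$ for $1\le i<N$.

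- A $B$ train starts $3L/2$ to the left of the centre, with $v=\gamma+qr$. All its $c_i$ are nonnegative.
- An $A$ train starts $3L/2$ to the right of the centre, with $v=\gamma-pr$. All its $c_i$ are nonpositive.

Each has mean length at most $L/8$. For small $c_0$, we also have $rT\le L/8$. By Lemma 4, with probability at least $1-C/N$, both trains stay on their own sides, at distances between $9L/8$ and $7L/4$ from the centre line.

On this event their joint potential is a barrier. Normalize it to equal $m$ between the trains. It is then at least $m$ everywhere and equals $m+N$ near the lateral sides. Apply Lemma 2. ∎

## 4. The macroscopic equation

### 4.1. Relaxed limits

Take units of height $j_n$, length $\ell_n$ and time $T_n$ with
$$j_n\to\infty,\qquad j_n/\ell_n\to0,\qquad T_n=\ell_n^2/(\gamma j_n).\tag{6}$$
For each $n$, take a system of clocks and a subsolution $g^n$. Put
$$u_n(t,x)=\frac1{j_n}\,g^n_{tT_n}\big(\lfloor\gamma tT_n+x\ell_n\rfloor\big),\qquad \bar u(t,x)=\limsup_{n\to\infty,\ (s,y)\to(t,x)}u_n(s,y).$$

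An upper semicontinuous function $u$ is a *viscosity subsolution* of (1) if $\varphi_t\le\varphi_x|\varphi_x|$ at every local maximum of $u-\varphi$ with $t>0$, for every smooth $\varphi$. Supersolutions are defined symmetrically. A viscosity solution is both.

We repeatedly use the following consequence of the Borel–Cantelli lemma. Given countably many sequences of events, each with probabilities tending to one, there is a subsequence along which almost surely each holds for all large $n$.

**Lemma 6 (Consistency).** *Along a subsequence, the following statements hold almost surely, simultaneously for all subsolutions with $u_n$ locally uniformly bounded.*

**(a)** *Let $m<M$, $t_1<t_2$, $x_0$ and $R>0$ be rational, with $(M-m)(t_2-t_1)<c_0\gamma R^2$. Suppose that, for large $n$ and $|x-x_0|\le2R$, we have $u_n\le m$ at time $t_1$ and $u_n\le M$ on $[t_1,t_2]$. Then, for large $n$, $u_n\le m$ for $t\in[t_1,t_2]$ and $|x-x_0|\le R$.*

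**(b)** $\bar u(0,x)=\limsup_{n\to\infty,\,y\to x}u_n(0,y)$.

**(c)** *$\bar u$ is a viscosity subsolution of (1).*

*Proof.* Part (a) is Lemma 5 with $L=R\ell_n$ and $N=\lceil(M-m)j_n\rceil+1$. Part (b) follows from (a), by taking $t_1=0$, then $R$ small, and then $t_2$ small.

For (c), we first construct travelling barriers. Let $F$ be a quadratic polynomial whose derivative does not vanish on a compact interval $I$, and let $w\in\mathbb R$. Let $y_1<\dots<y_N$ run through $I$ so that successive values of $F$ differ by $1/j_n$. Take a train with
$$r_i=\frac{j_n}{\ell_n}|F'(y_i)|,\qquad v=\gamma-\gamma w\frac{j_n}{\ell_n},$$
of type $A$ if $F'>0$ and of type $B$ if $F'<0$.

In Lemma 4 we have $\Lambda=O(\ell_n)$. So, with suitable initial position and additive constant, the rescaled potential of the train converges in probability to $F(x+wt)$. The convergence is uniform on bounded time intervals and for $x+wt\in I$. For $1<i<N$,
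$$c_i=\gamma\frac{j_n}{\ell_n}\big(|F'(y_i)|-w+o(1)\big).$$
The train is thus a barrier away from its ends whenever
$$F'\,(w-|F'|)>0\quad\text{on }I.\tag{7}$$
Choose the subsequence so that this convergence is almost sure for all rational parameters and starting times. The inequalities below are strict, so rational parameters suffice.

Now let $\bar u-\varphi$ have a local maximum at a positive time. Move this point to the origin and subtract a constant, so that $\bar u(0,0)=0$ and, nearby,
$$\bar u\le ax+bt+K(x^2+t^2),$$
where $a=\varphi_x$, $b=\varphi_t$ and $K\ge1$. Suppose that $b>a|a|$.

*Case $a\ne0$.* Choose $w$ with $a|a|<aw<b$, and put $F(y)=ay+2(K+1)y^2$. Then (7) holds near $0$. Since $x^2\le2(x+wt)^2+2w^2t^2$,
$$\bar u\le F(x+wt)+(b-aw)t+Ct^2-x^2.$$
Consider the rectangle $-R\le t\le\theta R^2$, $|x|\le R$, with $\theta$ and $R$ small. For some $\kappa>0$, we have $\bar u\le F(x+wt)-\kappa$ on its bottom and on the part where $|x|\ge R/2$. Lemma 2, applied to the train with profile $F-\kappa/2$, gives $\bar u(0,0)\le-\kappa/2$. This is a contradiction.

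*Case $a=0$.* Put $s=16KR^2/b$. For small $R$ and $|x|\le2R$, we have $\bar u<-8KR^2$ at time $-s$, and $\bar u<24KR^2$ for $|t|\le s$. The product in (a) is $O(R^4)$. So (a) applies and gives $\bar u(0,0)<0$, again a contradiction. ∎

### 4.2. Uniqueness

Write $\langle x\rangle=(1+x^2)^{1/2}$. Call a function on $[0,\infty)\times\mathbb R$ *moderate* if it is $O(\langle x\rangle^{3/5})$ on bounded time intervals. Consider initial data $U$ such that, for some $K$,
$$|U(x)-U(y)|\le K\log(2+|x|+|y|)\big(|x-y|^{1/3}+|x-y|\big).\tag{8}$$
Lipschitz functions satisfy (8). So does Brownian motion, almost surely, because its Hölder norms on unit intervals have Gaussian tails.

**Lemma 7 (Comparison for (1)).** *Let $u$ and $w$ be a moderate viscosity subsolution and supersolution, semicontinuous up to $t=0$. If $u(0,\cdot)\le U\le w(0,\cdot)$ and $U$ satisfies (8), then $u\le w$.*

*Proof.* Suppose that $u>w$ somewhere before time $S$. Put $\epsilon=\alpha^{1/4}$ and consider
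$$u(t,x)-w(t,y)-\frac{(x-y)^2}{2\epsilon}-\alpha\langle x\rangle-\frac{\beta}{S-t}.$$
For a fixed small $\beta$ and all small $\alpha$, its maximum is at least a fixed $\theta>0$. At a maximizer, the growth bound gives
$$\alpha\langle x\rangle+\frac{(x-y)^2}{4\epsilon}\le C\langle x\rangle^{3/5}.$$
Hence $|x|,|y|\le C\alpha^{-5/2}$, and $P=(x-y)/\epsilon$ satisfies $|P|\le C\alpha^{-7/8}$.

If the maximum is at $t=0$, then (8) gives $\theta\le C\epsilon^{1/5}\log^2(1/\alpha)$.

If it is at $t>0$, the standard doubling argument [7, Theorem 8.3] gives, for some $|\xi|\le1$,
$$\beta/S^2\le(P+\alpha\xi)|P+\alpha\xi|-P|P|\le\alpha(2|P|+\alpha)\le C\alpha^{1/8}.$$
Both alternatives fail as $\alpha\to0$. ∎

### 4.3. Scaling limit

**Theorem 1 (Scaling limit).** *Let $W$ be a standard two-sided Brownian motion. Almost surely, (1) has a unique moderate viscosity solution $u$ with $u(0,\cdot)=W$. Put*
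$$j=(\gamma\rho_0^2T)^{1/3},\qquad \ell=j^2/\rho_0.$$
*As $T\to\infty$, the functions $j^{-1}h_{tT}(\lfloor\gamma tT+x\ell\rfloor)$ converge in distribution to $u(t,x)$, locally uniformly on $[0,\infty)\times\mathbb R$.*

*Proof.* Along any sequence $T_n\to\infty$, these units satisfy (6). By Donsker's theorem, $u_n(0,\cdot)$ converges in distribution to $W$. By Kolmogorov's inequality, the variables
$$K_n=\sup_{k\ge0}\ 2^{-3k/5}\max_{|x|\le2^k}|u_n(0,x)|$$
are tight. Passing to a subsequence and using Skorokhod's representation, we may assume that both the initial functions and $K_n$ converge almost surely.

We first control growth. Fix positive integers $K$ and $S$, and put $m_k=Kj_n2^{3k/5}$. Apply Lemma 5 to the boxes centred at the origin with
$$L=2^k\ell_n,\qquad N=\lceil m_{k+3}\rceil,\qquad\text{duration }ST_n.$$
For large $n$, its conditions hold for all $k\ge k_0(K,S)$. The sum over $k$ of the failure probabilities is $O(1/j_n)$.

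Suppose that all these events hold and that $K_n\le K$. We claim that, for $k\ge k_0$,
$$|h_t(x)|\le m_{k+1}\quad\text{whenever }|x-\gamma t|\le2^k\ell_n,\ t\le ST_n.\tag{9}$$
Lemma 5, applied to $h$ and to $-h$, gives (9) provided that $|h|\le m_{k+3}$ in the box of twice this half-width.

For fixed $n$, this proviso holds almost surely for all sufficiently large $k$. Indeed, $|h_t(x)-h_0(x)|$ is at most the number of rings of one bond, and the maximum of these numbers over the box is $O(k)$. The proviso also follows from (9) for $k+1$. Downward induction proves (9).

Pass to a further subsequence on which these events eventually hold for all $K,S$, and on which Lemma 6 applies. By (9), the upper and lower relaxed limits $\bar u$ and $\underline u$ are moderate. Lemma 6, applied to $h$ and to $-h$, shows that they are a subsolution and a supersolution, both equal to $W$ at time zero.

Lemma 7 gives $\bar u\le\underline u$. So $u_n$ converges locally uniformly to a solution. By Lemma 7 again, this solution is unique, and hence is a function of $W$ alone. Every sequence therefore has a subsequence with the same limit law. ∎

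Uniqueness and the symmetries of $W$ imply two properties. For $\lambda>0$, the function $\lambda^{-1}u(\lambda^3t,\lambda^2x)$ has the law of $u$. Also, the process $x\mapsto u(1,x)-W(x)$ is stationary.

## 5. The speed of pruning

### 5.1. Erosion of a narrow subtree

**Lemma 8 (Erosion).** *There are $j_0$ and $\delta>0$ with the following property. Start from any configuration containing an edge of height $j\ge j_0$ and width at most $\delta\sqrt{j\tau}$. Then the function $g$ of Lemma 3 satisfies*
$$\mathsf P\big(\max_xg_\tau(x)\le3j/4\big)\ge1/2.$$

*Proof.* Otherwise there are counterexamples with $j_n\to\infty$ and widths $o(\ell_n)$, where $\ell_n=\sqrt{\gamma j_n\tau_n}$. Width is at least height, so (6) holds with $T_n=\tau_n$. Translate each edge to start at the origin, rescale $g$, and pass to the subsequence of Lemma 6. We have $0\le u_n\le1$, and $\bar u(0,x)=0$ for $x\ne0$.

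For large $R$, Lemma 6(a) shows that $u_n$ eventually vanishes on $2R\le|x|\le4R$ up to time $2$. The end particles move by single steps, so the support of $u_n$ remains in $[-2R,2R]$. It thus suffices to prove that $\bar u(1,\cdot)<3/4$.

For $s>0$, consider
$$w_1=\min\Big\{1,\Big(1+\frac x2+\frac t4\Big)_+\Big\},\qquad w_2=\min\Big\{1,\frac{(2\sqrt s-x)_+^2}{4(t+s)}\Big\}.$$
A test function touching $w_1$ from below has $\varphi_t=\varphi_x/2$ and $0\le\varphi_x\le1/2$. So $w_1$ is a supersolution. The function $w_2$ is the minimum of two $C^1$ solutions, so it is a supersolution too. Both dominate $\bar u$ at time zero, and hence at all times, by Lemma 7.

From $w_1$ we get $\bar u(1,x)\le1/2$ for $x\le-3/2$. From $w_2$, letting $s\to0$, we get $\bar u(1,x)\le9/16$ for $x\ge-3/2$.

Thus almost surely $\max u_n(1,\cdot)\le3/4$ for large $n$, which contradicts the choice of the counterexamples. ∎

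### 5.2. Narrow edges and the loss of particles

Call a finite edge of height $j$ *$\tau$-narrow* if its width is at most $\delta\sqrt{j\tau}$. The constant $\delta$ of Lemma 8 will be decreased once in the next proof.

**Lemma 9 (Narrow edges).** *For all $t\ge0$ and $\tau>0$,*
$$\nu_t(\tau\text{-narrow})\le C\big(\rho(t)-\rho(t+\tau)\big).$$

*Proof.* The *spine* of a finite edge of height $j$ is obtained by repeatedly passing to the leftmost child of maximal height. It contains one edge of each height $j,j-1,\dots,1$. Condition on the configuration at time $t$, and consider a $\tau$-narrow edge.

Suppose first that $j\ge j_0$. With probability at least $1/2$, the event of Lemma 8 occurs at time $t+\tau$. On this event, either an end particle of the edge has died, or the $A$ particle of its spine edge of height $\lceil j/4\rceil$ has died. Indeed, if all three were alive, the value of $g$ at the last particle would be $j-\lceil j/4\rceil+1>3j/4$.

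Suppose next that $j<j_0$. The leaf of the spine has width at most $\delta\sqrt{j_0\tau}$. Apply Lemma 3 to this leaf. By monotonicity of (2), its function $g$ stays below the potential of the system consisting of its two end particles alone.

In that system, the distance between the particles is a symmetric simple random walk of rate $2$, absorbed at zero. It avoids zero for time $\tau$ with probability at most $C\delta\sqrt{j_0}$. Decrease $\delta$ so that this is at most $1/2$. Then an end particle of the leaf dies with probability at least $1/2$.

Whenever the relevant event occurs, let the narrow edge send unit mass to the leftmost of the dead particles just identified. A particle is an end of at most one edge, and an edge lies on the spine of at most one edge of each height. So each particle receives at most $1+4+j_0$.

The particles alive at time $t$ and dead at time $t+\tau$ have density $\rho(t)-\rho(t+\tau)$. Mass transport completes the proof. ∎

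By (3), the edges of height at most $k$ that are not $\tau$-narrow have density at most
$$\sum_{j\le k}\frac1{\delta\sqrt{j\tau}}\le\frac2\delta\sqrt{\frac k\tau}.\tag{10}$$

**Theorem 2 (Upper bound).** *There is $C$ such that $\rho(t)\le Ct^{-1/3}$ for all $t>0$.*

*Proof.* Let $\tau\ge1$ and $k=\lceil\tau^{1/3}\rceil$. Every edge is taller than $k$, or $\tau$-narrow, or counted in (10). Lemmas 1 and 9 therefore give, for some $C_1>1$,
$$\rho(t)\le C_1\tau^{-1/3}+C_1\big(\rho(t)-\rho(t+\tau)\big).$$
Equivalently,
$$\rho(t+\tau)\le(1-1/C_1)\rho(t)+\tau^{-1/3}.$$
Choose $M$ with $(1-1/C_1)^M\le1/2$, and iterate $M$ times with $\tau=t/M$. For $t\ge M$, this yields
$$(2t)^{1/3}\rho(2t)\le2^{-2/3}\,t^{1/3}\rho(t)+C.$$
Since $\rho\le1$, it follows that $t^{1/3}\rho(t)$ is bounded. ∎

## 6. Decay law and segregation

Theorem 1 describes net charges, whereas $\rho$ counts all particles. The next lemma controls the oscillations that a uniform limit could miss.

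**Lemma 10 (Density and net charge).** *For $t\ge0$, $\tau>0$ and integers $L\ge1$,*
$$0\le\rho(t)-\frac{\mathsf E|h_t(L)-h_t(0)|}{L}\le C\big(\rho(t)-\rho(t+\tau)\big)+\frac{CL}\tau.\tag{11}$$

*Proof.* Let $n_k$ be the number of particles of level $k$ in $\{1,\dots,L\}$. It is odd for exactly $|h_t(L)-h_t(0)|$ levels. So the number of particles exceeds the absolute net charge by $2\sum_k\lfloor n_k/2\rfloor$.

This excess is at most twice the number of pairs of consecutive particles of equal level in the window. Each such pair is an edge of $h$ or of $-h$, of width at most $L$. By symmetry, the difference in (11) is therefore at most $4\nu_t(\text{width}\le L)$.

An edge of width at most $L$ is either $\tau$-narrow or has height less than $L^2/(\delta^2\tau)$. Apply Lemma 9 and (10). ∎

**Theorem 3 (Decay law).** *Let $u$ be the solution in Theorem 1. The limit*
$$c_*=\lim_{s\downarrow0}\frac{\mathsf E|u(1,s)-u(1,0)|}{s}$$
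*exists and lies in $(0,\infty)$. For every $\gamma\in(0,1]$ and $\rho_0\in(0,1]$,*
$$\lim_{t\to\infty}\Big(\frac{\gamma t}{\rho_0}\Big)^{1/3}\rho(t)=c_*.$$

*Proof.* Use the units of Theorem 1, and put
$$R_T(t)=\frac\ell j\,\rho(tT),\qquad \mu(t,s)=\frac{\mathsf E|u(t,s)-u(t,0)|}s.$$
Here $\ell/j=(\gamma T/\rho_0)^{1/3}$, so we must show that $R_T(1)\to c_*$.

The functions $R_T$ are nonincreasing, and by Theorem 2 they are locally uniformly bounded on $(0,\infty)$. By Helly's theorem, every sequence has a subsequence converging to a nonincreasing function $R$ at the continuity points of $R$.

The second bound of Lemma 1, with $k=\lfloor Kj\rfloor$, gives
$$\mathsf E\Big(\frac{|h_{tT}(\lfloor s\ell\rfloor)-h_{tT}(0)|}j-K\Big)_+\le\frac sK.$$
These rescaled increments are therefore uniformly integrable. By Theorem 1 and translation invariance, the expectations of their absolute values converge to $s\mu(t,s)$.

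Apply (11) at time $tT$, with time step $\tau T$ and $L=\lfloor s\ell\rfloor$. If $t$ and $t+\tau$ are continuity points of $R$, then in the limit
$$0\le R(t)-\mu(t,s)\le C\big(R(t)-R(t+\tau)\big)+Cs/\tau.\tag{12}$$
Letting $s\downarrow0$ and then $\tau\downarrow0$ shows that $\mu(t,s)\to R(t)$ as $s\downarrow0$.

Self-similarity gives $\mu(t,s)=t^{-1/3}\mu(1,st^{-2/3})$. Hence $c_*$ exists and is finite, and $R(t)=c_*t^{-1/3}$ on a dense set. By monotonicity this identity holds everywhere. It follows that $R_T(1)\to c_*$.

Finally, suppose that $c_*=0$. By the left inequality in (12) and self-similarity, $u(1,s)=u(1,0)$ almost surely for every $s>0$. Then
$$W(s)=\big(u(1,0)-W(0)\big)-\big(u(1,s)-W(s)\big).$$
The two terms on the right have the same law, which does not depend on $s$. So the family $\{W(s)\}_{s>0}$ would be tight, which is false. Thus $c_*>0$. ∎

**Corollary 1 (Segregation scale).** *Let $N_A$ and $N_B$ count the two species in $\{1,\dots,L(t)\}$ at time $t$, where $L(t)\ge1$. As $t\to\infty$,*
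$$\frac{\mathsf E|N_A-N_B|}{\mathsf E(N_A+N_B)}\longrightarrow\begin{cases}1&\text{if }L(t)/t^{2/3}\to0,\\0&\text{if }L(t)/t^{2/3}\to\infty.\end{cases}$$

*Proof.* In the first case, divide (11) by $\rho(t)$ and take $\tau=\theta t$. By Theorem 3, the upper limit of the right side is at most $C\theta$, and $\theta>0$ is arbitrary.

In the second case, Lemma 1 with $k=\lfloor\sqrt L\rfloor$ gives $\mathsf E|N_A-N_B|\le2\sqrt L$. The denominator is of order $Lt^{-1/3}$. ∎

## 7. Discussion

In ballistic annihilation, a subtree is removed at a time determined by its total length [13]. In the driven model the removal time is random, and is bounded in terms of height and width. This weaker description still determines the decay, because Lemma 1 holds whatever the order of the annihilations. The bias enters only through the speed of pruning.

We have characterized $c_*$ but have not computed it. The Hamiltonian in (1) is neither convex nor concave, so the Hopf–Lax formula is unavailable. An explicit law for the pruned Brownian tree, analogous to the prune invariance in [13], would determine the constant.

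The argument relies on particles keeping their order, and so is confined to one dimension. The exponents predicted in [8] for higher dimensions are not addressed here.

## References

1. G. Barles and B. Perthame, Discontinuous solutions of deterministic optimal stopping time problems, *RAIRO Modél. Math. Anal. Numér.* 21 (1987).
2. G. Barles and P. E. Souganidis, Convergence of approximation schemes for fully nonlinear second order equations, *Asymptotic Anal.* 4 (1991).
3. V. Belitsky, Asymptotic behavior of the density for two-particle annihilating exclusion, *J. Stat. Phys.* 78 (1995).
4. V. Belitsky and P. A. Ferrari, Ballistic annihilation and deterministic surface growth, *J. Stat. Phys.* 80 (1995).
5. I. Benjamini, P. A. Ferrari and C. Landim, Asymmetric conservative processes with random rates, *Stochastic Process. Appl.* 61 (1996).
6. M. Bramson and J. L. Lebowitz, Asymptotic behavior of densities for two-particle annihilating random walks, *J. Stat. Phys.* 62 (1991).
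7. M. G. Crandall, H. Ishii and P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, *Bull. Amer. Math. Soc.* 27 (1992).
8. I. Ispolatov, P. L. Krapivsky and S. Redner, Kinetics of $A+B\to0$ with driven diffusive motion, *Phys. Rev. E* 52 (1995).
9. J. R. Jackson, Networks of waiting lines, *Operations Research* 5 (1957).
10. S. A. Janowsky, Asymptotic behavior of $A+B\to$ inert for particles with a drift, *Phys. Rev. E* 51 (1995).
11. S. A. Janowsky, Spatial organization in the reaction $A+B\to$ inert for particles with a drift, *Phys. Rev. E* 52 (1995).
12. C. Kipnis, Central limit theorems for infinite series of queues and applications to simple exclusion, *Ann. Probab.* 14 (1986).
13. Y. Kovchegov and I. Zaliapin, Dynamical pruning of rooted trees with applications to 1D ballistic annihilation, arXiv:1707.01984.
14. V. Malyshev, M. Menshikov, S. Popov and A. Wade, Dynamics of finite inhomogeneous particle systems with exclusion interaction, *J. Stat. Phys.* 190 (2023).
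15. J. Neveu, Erasing a branching tree, *Adv. Appl. Probab.*, supplement (1986).
16. A. A. Ovchinnikov and Ya. B. Zeldovich, Role of density fluctuations in bimolecular reaction kinetics, *Chem. Phys.* 28 (1978).
17. S.-C. Park and F. Thompson, Effective hardcore exclusion without exclusion: two-species pair annihilation revisited, arXiv:2608.30630.
18. F. Rezakhanlou, Continuum limit for some growth models, *Stochastic Process. Appl.* 101 (2002).
19. D. Toussaint and F. Wilczek, Particle–antiparticle annihilation in diffusive motion, *J. Chem. Phys.* 78 (1983).
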